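\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\So}{\mathbb S^1_2}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A hyperbolic tetrahedron and the $K(2)$-local sphere at the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $K(2)$-local sphere at the prime $2$ is the homotopy fixed point spectrum of an explicit discrete group, a central extension of a cocompact Kleinian group. We then identify the duality resolution with a cell decomposition of hyperbolic $3$-space. This gives closed formulas for all of its differentials, and a topological realization which is Spanier--Whitehead self-dual. Two other decompositions give $2$-primary duality sequences for the spectra $Q(\ell)$.
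\end{abstract}

\maketitle

\section{Introduction}

Chromatic homotopy theory assembles the sphere from its $K(n)$-localizations. By Devinatz and Hopkins, each of these is the continuous homotopy fixed point spectrum of a profinite group acting on a Lubin--Tate spectrum \cite{DH}. At height one the profinite group is $\Z_p^\times$, and it can be exchanged for a discrete subgroup $\pm\ell^{\Z}$. This subgroup acts on a line, and the vertices and edges of the line give the classical fiber sequence for the image of $J$.

At height two, the usual substitute for that sequence is the duality resolution of Goerss, Henn, Mahowald, and Rezk, first constructed at the prime $3$ \cite{GHMR}. Its algebraic form at the prime $2$ was worked out by Beaudry \cite{Bea} and realized in spectra by Bobkova and Goerss \cite{BG}:
\begin{equation}\label{eq:BG}
E^{h\So}\to E^{hG_{24}}\to E^{hC_6}\to E^{hC_6}\to\Sigma^{48}E^{hG_{24}}.
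\end{equation}
It was later extended over the Galois group \cite{BBH}.

Two problems about this resolution have remained open. One is to find its middle map, which is produced by a lifting argument and has been known only through congruences. The other is to show that it is dual to itself as a tower of spectra. At the prime $3$, Behrens established self-duality by calculation, using a spectrum $Q(2)$ built from isogenies, but could not describe the middle map \cite{Beh1}. He singled out the absence of a natural map joining the two halves as a major gap in the subject \cite[Remark 1.6.4]{Beh2}. At the prime $2$, Behrens and Ormsby noted that (\ref{eq:BG}) appears to consist of two dual halves, showed that $Q(3)$ cannot be one of them, and left open what form the duality should take \cite{BO}. Bobkova took a first step by computing the duals of the individual terms \cite{Bob}.

We solve both problems by finding the height-two counterpart of $\pm\ell^{\Z}$ at the prime $2$. Dense discrete subgroups of the stabilizer group have been studied before \cite{GMS,BL,Beh2}. Modulo their centers those groups act on trees, whereas the stabilizer group modulo its center has dimension three.

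Our construction resembles Lawson's treatment of the Shimura curve of discriminant $15$ \cite{Law}. He obtains spectra from a one-dimensional summand of the $2$-divisible group of an abelian surface. To control them he uses a hyperbolic fundamental domain for a group of quaternions, the double covers cut out by its quadratic characters, and an Atkin--Lehner isogeny which becomes an involution once a scalar is removed. Similar devices appear here for quaternions attached to the surface $C\otimes\Z[\frac{1+\sqrt{-7}}2]$, where $C$ is the supersingular elliptic curve. Its $2$-divisible group splits because $-7$ is a $2$-adic square. The quaternions now have an imaginary quadratic center, and a tetrahedron takes the place of Lawson's hexagon. The idea that a Kleinian group can have a $p$-adic analytic pro-$p$ completion is due to Calegari--Dunfield and Boston--Ellenberg, whose examples are at odd primes \cite{CD,BE}.

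Here are the objects involved and the results about them.

Let $C$ be the curve $y^2+y=x^3$ over $\F_2$. Its geometric endomorphism ring is the Hurwitz order $\OO$, and $\DD=\OO\otimes\Q_2$ is the division algebra with basis $1,i,j,k$ and reduced norm $N$. Let $E$ be the Lubin--Tate spectrum of $C$ over $\F_4$. The Frobenius of $C$ has square $-2$, so the extended Morava stabilizer group and its quotient by $\Z_2^\times$ are
\[
G=\DD^\times/(-2)^{\Z},\qquad \bar G=\DD^\times/\Q_2^\times .
\]
The subgroup $\So\subset G$ consists of the quaternions of norm $\pm1$.

Let $a,b\in\Z_2$ be the roots of $x^2-x+2$, with $a\equiv-5$ and $b\equiv6$ mod $32$. Put
\[
\omega=\tfrac12(-1+i+j+k),\qquad \alpha=1+b\omega,\qquad \lambda=aj+k .
\]
Their norms are $1$, $-1$, and $-b$. We have $G_{24}=\OO^\times$ and $C_6=\langle-\omega\rangle$. Let $\Gamma\subset G$ be generated by $\omega$, $i+j$, $\alpha$, and $\lambda$, and give it the discrete topology.

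Our first result (Theorem~\ref{thm:sphere}) is an equivalence
\[
L_{K(2)}S\simeq E^{h\Gamma}.
\]
The group $\Gamma$ is a central extension, by $\Z\times\Z/2$, of a cocompact group of isometries of hyperbolic $3$-space $\HH$. This group preserves a tessellation by tetrahedra, and each of the three pairs of opposite edges of a tetrahedron determines a self-dual cell decomposition of $\HH$.

The second result (Theorem~\ref{thm:alg}) identifies the algebraic duality resolution with the completed cellular chains of one of these. Writing $x'=\lambda x\lambda^{-1}$, its three differentials are given exactly by
\[
\alpha-1,\qquad (1+\omega'+\omega'^2)(1+k\alpha^{-1}),\qquad (1+i'+j'+k')(1-\alpha'^{-1}),
\]
where sums are taken in the group ring. The third (Theorem~\ref{thm:top}) says that the skeletal filtration realizes this complex by a self-dual tower with the terms (\ref{eq:BG}). The duality is Poincar\'e duality on a closed $3$-orbifold.

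The last result (Theorem~\ref{thm:Q}) comes from the other two pairs of edges. For a prime $\ell\equiv\pm3$ mod $8$, the $K(2)$-local spectrum $Q(\ell)$ is an algebra over a quadratic Galois extension $\tilde S$ of the sphere, with unit $\eta$. We obtain a cofiber sequence
\[
D_{\tilde S}Q(\ell)\xrightarrow{\ \sigma\circ D\eta\ }\tilde S\xrightarrow{\ \eta\ }Q(\ell),
\]
where $\sigma$ is the Galois involution. This differs by $\sigma$ from the sequence proposed in \cite[Conjecture 1.6.1]{Beh2}. The twist is the action of the half-turn that exchanges the two halves.

We do not show that every tower realizing the algebraic resolution is equivalent to ours. We also do not know a counterpart of $\Gamma$ at higher heights.

Throughout, spectra, smash products $\otimes$, and colimits are $K(2)$-local at the prime $2$. We write $D_R=F_R(-,R)$ for duality of $R$-modules, and fix a finite complex $\Phi$ of type $2$.

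\section{Hyperbolic uniformization}

Let $x\cdot y$ be the symmetric bilinear form on $\DD$ with $x\cdot x=N(x)$. Consider
\[
r_1=1,\qquad r_2=\omega,\qquad r_3=-i-j,\qquad r_4=-1+ai+bj-2k .
\]
Since $a+b=1$ and $ab=2$, their Gram matrix is
\[
\begin{bmatrix}
1&-\frac12&0&-1\\ -\frac12&1&-1&0\\ 0&-1&2&-1\\ -1&0&-1&2
\end{bmatrix},
\]
of determinant $-7/4$. So their rational span $\Lambda$ has signature $(3,1)$, and $\Lambda\otimes\Q_2=\DD$. Let $\HH$ be the space of negative lines in $\Lambda\otimes\mathbb R$.

The reflections $s_m$ in the $r_m$ generate a Coxeter group $W$. The products $s_1s_2$ and $s_3s_4$ have order $3$, the products $s_2s_3$ and $s_4s_1$ have order $4$, and $s_1s_3$ and $s_2s_4$ have order $2$. This is one of the nine compact hyperbolic tetrahedral groups, whose arithmetic is classical \cite{MR}. A fundamental domain is a compact tetrahedron $T$ with faces $F_1,\dots,F_4$. Each vertex stabilizer is the symmetry group of a cube.

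Define similitudes of $\Lambda$ by
\[
\tau_3\colon(r_1,r_2,r_3,r_4)\mapsto(r_2,r_1,r_4,r_3),\qquad
\tau_4\colon(r_1,r_2,r_3,r_4)\mapsto(r_4,r_3,2r_2,2r_1),
\]
and $\tau_2=\tau_3\tau_4$. They act on $\HH$ as half-turns preserving $T$. The half-turn $\tau_n$ reverses both edges with dihedral angle $\pi/n$, and sends each of the other four edges to its opposite. Let $W^+\subset W$ be the rotation subgroup and set
\[
\Pi=W^+\rtimes\{1,\tau_2,\tau_3,\tau_4\}.
\]
This is a group of similitudes of $\Lambda$ modulo $\Q^\times$. It acts properly and cocompactly on $\HH$, preserving orientation.

\begin{prop}\label{prop:embed}
Let $\mu=-bi+j-ak$. There is an injective homomorphism $\Pi\to\bar G$ with
\[
s_ms_n\mapsto r_mr_n^{-1},\qquad \tau_3\mapsto\mu,\qquad\tau_4\mapsto\lambda .
\]
\end{prop}

\begin{proof}
A transformation of $\DD$ of the form $x\mapsto gxh$ determines the class of $g$ in $\bar G$, compatibly with composition. We have $s_m(x)=-r_m\bar x\bar r_m^{-1}$, so $s_ms_n$ has this form with $g=r_mr_n^{-1}$. Direct multiplication gives
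\begin{align*}
\lambda r_2\lambda^{-1}&=r_3r_4^{-1}=\tfrac12(-1-i+3j+(b-a)k),&
\lambda r_4\lambda^{-1}&=\bar r_4,\\
\lambda r_3\lambda^{-1}&=r_2\bar r_4=i-(1+a)j-(1+b)k,&
\mu r_2\mu^{-1}&=\bar r_2,\\
\mu r_3\mu^{-1}&=r_4\bar r_2,&
\mu r_4\mu^{-1}&=r_3\bar r_2 .
\end{align*}
Hence $\tau_3(x)=\mu x\mu^{-1}r_2$ and $\tau_4(x)=\lambda x\lambda^{-1}r_4$. This defines the homomorphism.

An element of the kernel is represented by a map $x\mapsto xh$ preserving $\Lambda$. Then $h\in\Lambda$, so $h$ has rational trace, and right multiplication by its pure part $h_0$ also preserves $\Lambda$. The alternating form $x\cdot(yh_0)$ on $\Lambda$ has determinant $-\frac74N(h_0)^2$. This must be a rational square, so $h_0=0$.
\end{proof}

From now on we regard $\Pi$ as a subgroup of $\bar G$. Let $V\cong\Sigma_4$ be the stabilizer of the vertex $v=F_1\cap F_2\cap F_3$. It is generated by $\omega$ and $i+j$, so a comparison of orders gives
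\[
V=\OO[\tfrac12]^\times/\Z[\tfrac12]^\times .
\]
Its normal Klein subgroup is $V_0=\{1,i,j,k\}$.

The norm induces $\nu\colon\bar G\to\Q_2^\times/(\Q_2^\times)^2\cong(\Z/2)^3$. Proposition~\ref{prop:embed} gives
\begin{equation}\label{eq:nu}
\nu(W^+)=\nu(V)=\langle2\rangle,\qquad \nu(\tau_2)=3,\qquad\nu(\tau_3)=-2,\qquad\nu(\tau_4)=10 .
\end{equation}
Thus $\Pi/W^+\to\bar G/\nu^{-1}\langle2\rangle$ is an isomorphism. We call $g\in\bar G$ \emph{even} if $\nu(g)$ has even valuation. The even elements are those whose lifts to $G$ act trivially on the residue field $\F_4$ of $E_0$.

\begin{cor}\label{cor:ext}
There is a central extension $1\to\pm a^{\Z}\to\Gamma\to\Pi\to1$.
\end{cor}

\begin{proof}
The group $\Pi$ is generated by $V$, $\tau_3$, and $\tau_4$, and
\begin{equation}\label{eq:alpha}
\mu(j-k)=-2\alpha .
\end{equation}
So $\Gamma$ has image $\Pi$. The four generators have coordinates in $\Q(\sqrt{-7})$ and norms in $\Z[a,\frac12]^\times=\pm a^{\Z}b^{\Z}$. Any scalar in the group they generate therefore lies in $\pm a^{\Z}b^{\Z}$. Modulo $(-2)^{\Z}$ this is $\pm a^{\Z}$. Conversely, $\Gamma$ contains $i^2=-1$ and $\lambda^2=b$.
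\end{proof}

\section{Cohomology of a congruence cover}

In this section cohomology has coefficients in $\F_2$, and is continuous for profinite groups. Let $\mm$ be the maximal ideal of $\OO\otimes\Z_2$, so that $\mm^2=(2)$. Let $P$ and $K$ be the images in $\bar G$ of the norm-one elements of $1+\mm$ and $1+\mm^3$ respectively. Both are open normal pro-$2$ subgroups.

\begin{prop}\label{prop:cong}
The group $K$ is torsion-free, $\nu^{-1}\langle2\rangle=K\rtimes V$, and $P=K\rtimes V_0$. Moreover, $\dim H^1(K)^{V_0}\ge2$.
\end{prop}

\begin{proof}
For $0\ne y\in\mm^3$ we have $2y+y^2\neq0$, so $1+\mm^3$ is torsion-free. In particular its norm-one subgroup maps isomorphically to $K$.

The image of $1+\mm$ has index $6$ in $\bar G$. An element of $1+\mm$ with $\nu\in\langle2\rangle$ has square norm and can be rescaled within $1+\mm$ to have norm one. So $P$ has index at most $6$ in $\nu^{-1}\langle2\rangle$.

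If $x=1+2y\in1+\mm^2$ has norm one, then $y$ has even trace. Hence $y$ is $0$ or $1$ mod $\mm$, and one of $\pm x$ lies in $1+\mm^3$. So $P/K$ embeds in $\mm/\mm^2$, which has order $4$. Since $V$ has order $24$ and meets $K$ trivially, both index bounds are attained, and the two decompositions follow.

The homomorphism $K\to\mm^3/\mm^4\cong\F_2^2$ is invariant under conjugation by $1+\mm$. It is onto because $N(1+\mm^3)\subset1+4\Z_2=N(1+4\Z_2[\omega])$.
\end{proof}

Write $\Pi_K=\Pi\cap K$ and $\Pi_P=\Pi\cap P$. By (\ref{eq:nu}) and Proposition~\ref{prop:cong}, $\Pi$ surjects onto $\bar G/K$, and each of the four vertex groups of $T$ maps isomorphically to $W^+/\Pi_K$.

The quotient $M=\HH/\Pi_K$ is a closed aspherical $3$-manifold. By the theorems of Lazard and Serre, $K$ is a Poincar\'e duality group of dimension $3$ \cite{Laz,Ser}. We compare the two through the restriction map
\[
f\colon H^*(K)\to H^*(\Pi_K)=H^*(M).
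\]

\begin{prop}\label{prop:degree}
The map $f$ is nonzero on $H^3$.
\end{prop}

\begin{proof}
The group $\Pi_P/\Pi_K\cong V_0$ acts on $M$, with equivariant cohomology $H^*(\Pi_P)$. A fixed point has noncyclic stabilizer, so it lies over a vertex of $T$. There is exactly one point of $M$ over each vertex. So there are four fixed points, and restriction to them is restriction to the four subgroups $\tau V_0\tau^{-1}$, for $\tau\in\{1,\tau_2,\tau_3,\tau_4\}$.

The group $V_0$ is its own centralizer in $\bar G$, so its normalizer is $V$. As $\tau_n\notin\nu^{-1}\langle2\rangle$, the group $\tau_nV_0\tau_n^{-1}$ is not conjugate to $V_0$ in $P$. By compactness the same holds in a finite quotient of $P$ into which all four subgroups inject. Quillen's stratification theorem \cite{Qui} implies that, for a finite group, an elementary abelian subgroup supports a class which vanishes on all elementary abelian subgroups not containing a conjugate of it. We thus obtain $z\in H^d(P)$, for some $d$, which is nonzero on $V_0$ and zero on the other three.

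Consider integration over the fiber, $\int_M\colon H^d(\Pi_P)\to H^{d-3}(V_0)$. The tangent representation at each fixed point is the sum of the three nontrivial characters, so its Euler class $e$ is nonzero. The localization formula \cite{AP} expresses $\int_Mz$ as the sum, over the fixed points, of the restriction of $z$ divided by $e$. Hence
\[
\textstyle\int_Mz=z|_{V_0}/e\neq0 .
\]
On the other hand, $\int_M$ is the edge map to the top row of the Hochschild--Serre spectral sequence for $\Pi_K\subset\Pi_P$. The spectral sequence for $K\subset P$ also has its top row in degree $3$. So $\int_Mz$ is in the image of
\[
H^{d-3}(V_0;H^3(K))\to H^{d-3}(V_0;H^3(M)),
\]
and this map is nonzero.
\end{proof}

\begin{prop}\label{prop:iso}
The map $f$ is an isomorphism.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:degree} and Poincar\'e duality for $K$, the map $f$ is injective. Furthermore, the annihilator $I\subset H^1(M)$ of $fH^2(K)$ is a $V_0$-stable complement to $fH^1(K)$.

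Let $W'$ be the normal closure in $W$ of $(s_2s_3)^2$ and $(s_4s_1)^2$. Then $W/W'\cong\Sigma_3\times\Sigma_3$, so $W'$ has index $18$ in $W^+$. Each of these two involutions commutes with a reflection and lies in the normal Klein subgroup of a vertex group. Since $W^+$ is the product of $\Pi_P$ with any vertex group, $W'$ is generated by the $\Pi_P$-conjugates of two Klein subgroups of $\Pi_P$. It has index $3$ in $\Pi_P$. A homomorphism $\Pi_P\to\F_2$ is therefore determined on those two subgroups, and $\dim H^1(\Pi_P)\le4$.

As $\Pi_P=\Pi_K\rtimes V_0$, we have
\[
H^1(\Pi_P)\cong H^1(V_0)\oplus H^1(K)^{V_0}\oplus I^{V_0}.
\]
The first two summands already have total dimension at least $4$. So $I^{V_0}=0$, and $I=0$ because $V_0$ is a $2$-group. Thus $f$ is bijective on $H^1$. By duality on both sides, its source and target have equal dimension in every degree.
\end{proof}

\section{Spectra}

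\begin{defn}
A homomorphism $\Delta\to H$ from a discrete group to a compact $2$-adic Lie group is a \emph{model} if it has dense image and induces an isomorphism on cohomology with coefficients in every finite discrete $H$-module of $2$-power order.
\end{defn}

By Shapiro's lemma, a model restricts to a model over any open subgroup. By the Hochschild--Serre spectral sequence, a map of extensions which is a model on kernels and on quotients is a model. If $H$ is pro-$2$, it suffices to have an isomorphism with coefficients in $\F_2$: density is detected by $H^1$, and every finite module has a filtration with trivial quotients.

For example, $\Z\to\Z_2$ is a model. So is the identity map from the discrete group $\Z_2$, whose mod $2$ homology is the exterior algebra on $\Z_2/2$. So is $\pm n^{\Z}\to\Z_2^\times$ for any unit $n\equiv\pm3$ mod $8$. Proposition~\ref{prop:iso} and Corollary~\ref{cor:ext} now give the following.

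\begin{cor}\label{cor:model}
The inclusions $\Pi\to\bar G$ and $\Gamma\to G$ are models.
\end{cor}

Let $G''\subset G'$ be closed subgroups of $G$, with $G''$ normal in $G'$. Put
\begin{equation}\label{eq:setup}
H=G'/G'',\qquad R=E^{hG'},\qquad A=E^{hG''}.
\end{equation}
We use the following facts from \cite{DH,Dev,Rog}.
\begin{itemize}
\item $A$ is the colimit of $H/U$-Galois extensions $A_U$ of $R$, over the open normal subgroups $U\subset H$.
\item Each $\pi_t(A\otimes\Phi)$ is a finite discrete $H$-module.
\item $R$ is the totalization of the Amitsur complex of $R\to A$. After smashing with $\Phi$, the homotopy groups of this complex are the continuous cochains on $H$ with values in $\pi_*(A\otimes\Phi)$.
\end{itemize}

\begin{prop}\label{prop:descent}
If $\Delta\to H$ is a model, then $R\to A^{h\Delta}$ is an equivalence.
\end{prop}

\begin{proof}
The Amitsur complex maps to the cosimplicial spectrum $\prod_{\Delta^\bullet}A$ which computes $A^{h\Delta}$. On $\pi_*(-\otimes\Phi)$ this map restricts continuous cochains on $H$ to cochains on $\Delta$. It is thus an isomorphism on $E_2$-terms, and so an equivalence on totalizations after smashing with $\Phi$. Smashing with $\Phi$ detects $K(2)$-local equivalences.
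\end{proof}

Taking $G'=G$ and $G''=1$, we reach the first result.

\begin{thm}\label{thm:sphere}
The unit $L_{K(2)}S\to E^{h\Gamma}$ is an equivalence of $E_\infty$ rings.
\end{thm}

\section{Poincar\'e duality}

Keep the notation (\ref{eq:setup}). Let $\Delta\to H$ be a model, with $\Delta$ virtually torsion-free. Suppose $\Delta$ acts properly and cocompactly by isometries on $\MM$, which is $\HH$ or the real line, and fix an invariant triangulation. For an invariant subcomplex $X$, put
\[
A(X)=F(X_+,A)^{h\Delta}.
\]
This is a commutative algebra over $A(\MM)\simeq R$.

Let $S^{\MM}$ be the one-point compactification of $\MM$, a sphere with $\Delta$-action. For any spectrum $Y$ with $\Delta$-action there is an equivalence
\begin{equation}\label{eq:PD}
\bigl(Y\otimes S^{-\MM}\otimes(\MM\setminus X)_+\bigr)_{h\Delta}\simeq
\operatorname{fib}\bigl(Y^{h\Delta}\to F(X_+,Y)^{h\Delta}\bigr),
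\end{equation}
natural in $Y$ and $X$. Indeed, for a torsion-free normal subgroup $\Delta'$ of finite index, this is Poincar\'e--Lefschetz duality with local coefficients on the closed manifold $\MM/\Delta'$ \cite{MS}. That equivalence is $\Delta/\Delta'$-equivariant, and for a finite group the norm from homotopy orbits to homotopy fixed points is a $K(2)$-local equivalence \cite{HSa}.

With $X$ empty, (\ref{eq:PD}) gives a natural $\Delta$-invariant map $\theta_Y\colon Y\otimes S^{-\MM}\to Y^{h\Delta}$. The $R$-linear map $\theta_A$ is adjoint to a $\Delta$-equivariant $A$-linear map
\[
\Theta\colon A\otimes S^{-\MM}\to D_RA .
\]
The next statement is a form of the linearization of the dualizing sphere studied in \cite{BGHS}. We need it for this particular map.

\begin{prop}\label{prop:theta}
The map $\Theta$ is an equivalence.
\end{prop}

\begin{proof}
Let $Y=F_R(A,A)$, with $\Delta$ acting on the target, so that $Y^{h\Delta}=D_RA$. By naturality, $\Theta$ is the composite of $\theta_Y$ with the map $A\to Y$ given by multiplication. Galois theory gives
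\[
Y\simeq\lim_UF_R(A_U,A)\simeq\lim_UA\otimes(H/U)_+,
\]
where $\Delta$ acts diagonally and $A\to Y$ includes the identity coset. Let $\Delta_U$ be the preimage of $U$. Applying (\ref{eq:PD}) to each term identifies $\Theta$ with the limit of the canonical maps
\[
A\otimes S^{-\MM}\to(A\otimes S^{-\MM})_{h\Delta_U}.
\]

Smash with $\Phi$ and consider the homotopy orbit spectral sequences. For small $U$ they have finite terms and lie in filtrations at most $\dim H$, so we may pass to their inverse limit. For a finite module $B$, the group $\lim_UH_s(\Delta_U;B)$ is Pontryagin dual to $\operatorname{colim}_UH^s_c(U;B^\vee)$. It is therefore $B$ when $s=0$ and zero otherwise.
\end{proof}

\begin{prop}\label{prop:lefschetz}
Let $X$ and $X'$ be disjoint invariant subcomplexes such that $X'\to\MM\setminus X$ is a homotopy equivalence. Then there is a cofiber sequence
\[
D_RA(X')\xrightarrow{D\eta}R\xrightarrow{\eta}A(X),
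\]
natural in $X$ and $X'$.
\end{prop}

\begin{proof}
By (\ref{eq:PD}) and Proposition~\ref{prop:theta}, the fiber of $\eta$ is $(D_RA\otimes X'_+)_{h\Delta}$. Its map to $R$ is induced by evaluation at $1\in A$. For any $R$-module $Y$, evaluation also gives a map
\begin{equation}\label{eq:eval}
(F_R(A,Y)\otimes X'_+)_{h\Delta}\to F_R(A(X'),Y).
\end{equation}
When $Y=R$ this is a map over $R$, so it suffices to show that it is an equivalence.

By induction on the finitely many orbits of cells, we may take $X'=\Delta/F$ with $F$ finite. In that case the composite
\[
F_R(A,Y)_{hF}\to F_R(A^{hF},Y)\simeq F_R(A_{hF},Y)=F_R(A,Y)^{hF}
\]
is the norm, which is an equivalence.
\end{proof}

\begin{cor}\label{cor:shift}
If $R=E^{h\So}$, then $D_RY\simeq\Sigma F(Y,L_{K(2)}S)$ for every $R$-module $Y$.
\end{cor}

\begin{proof}
The norm identifies $G/\So$ with $\Z_2\times\Z/2$. This has the model $\Z\times\Z/2$, acting on the line through $\Z$. Proposition~\ref{prop:theta} gives an equivalence of $R$-modules $F(R,L_{K(2)}S)\simeq\Sigma^{-1}R$, and the claim follows by adjunction.
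\end{proof}

\section{The duality resolution}

\subsection{Cell decompositions}\label{sec:cells}

Let $\eps,\eps'$ be opposite edges of $T$. Bisecting both divides $T=\eps*\eps'$ into four simplices, and their $W$-translates triangulate $\HH$. Give color $0$ to the endpoints of $\eps$, color $1$ to its midpoint, color $2$ to the midpoint of $\eps'$, and color $3$ to the endpoints of $\eps'$. Every $3$-simplex then has one vertex of each color.

Let $X_n$ be the full subcomplex on the vertices of color at most $n$. The link of a vertex of color $n$ meets $X_{n-1}$ in an $(n-1)$-sphere. So the $X_n$ are the skeleta of a cell decomposition of $\HH$, with one $n$-cell for each vertex of color $n$. The $1$-cells are the translates of $\eps$. The $2$-cells and $3$-cells are dual to the translates of $\eps'$ and of its endpoints.

A half-turn $\tau$ exchanging $\eps$ and $\eps'$ reverses the order of the colors. Hence $\tau X_{2-n}$ is the full subcomplex on the colors greater than $n$, and
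\begin{equation}\label{eq:retract}
\tau X_{2-n}\text{ is a deformation retract of }\HH\setminus X_n .
\end{equation}

\subsection{The algebraic resolution}

For the rest of this section take $\eps=F_1\cap F_2$, oriented away from $v$, and $\eps'=\tau_4\eps=F_3\cap F_4$. Let
\[
H=\So/\{\pm1\}=\nu^{-1}\{\pm1\},\qquad \Delta=\Pi\cap H .
\]
Then $\Delta\to H$ is a model by Corollary~\ref{cor:model}. By (\ref{eq:nu}), $\Delta$ is the even subgroup of $W^+\rtimes\langle\tau_3\rangle$, so it preserves the colors. Recall that a prime on an element or subgroup denotes conjugation by $\lambda$.

\begin{prop}\label{prop:chains}
The group $\Delta$ has one orbit of cells in each dimension. There are oriented representatives $e_0,e_1,e_2,e_3$, whose stabilizers are the images of $G_{24},C_6,C_6',G_{24}'$ and preserve their orientations, such that
\begin{equation}\label{eq:diffs}
\begin{aligned}
\partial e_1&=(\alpha-1)\,e_0,\\
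\partial e_2&=(1+\omega'+\omega'^2)(1+k\alpha^{-1})\,e_1,\\
\partial e_3&=(1+i'+j'+k')(1-\alpha'^{-1})\,e_2 .
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
The group $W^+\rtimes\langle\tau_3\rangle$ is transitive on the vertices of each color. In it, $v$ has stabilizer $V$ and the midpoint of $\eps$ has stabilizer $\langle\omega,\tau_3\rangle$. Both contain elements which are not even. So $\Delta$ is still transitive on colors $0$ and $1$, with stabilizers $G_{24}/\{\pm1\}$ and $\langle\omega\rangle$. Conjugating by $\tau_4=\lambda$ handles colors $3$ and $2$. The stabilizers preserve orientations because $\Delta$ preserves that of $\HH$ and reverses neither $\eps$ nor $\eps'$.

Put $e_0=v$ and $e_1=\eps$. By (\ref{eq:alpha}) we have $\alpha=\tau_3h$, where $h\in V$ is the class of the quaternion $j-k$. So $\alpha v=\tau_3v$ is the other endpoint of $\eps$, which gives the first formula. Since $\tau_3$ reverses $\eps$, we also get $\alpha^{-1}e_1=-he_1$.

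Six tetrahedra surround $\eps'$, and the $2$-cell $e_2$ dual to $\eps'$ is bounded by their six opposite edges. As $s_3s_4=\omega'$, we can orient it so that
\[
\partial e_2=\sum_{g\in\langle s_3,s_4\rangle}\det(g)\,g\eps=(1+\omega'+\omega'^2)(\eps-s_3\eps).
\]
Now $s_3\eps=s_3s_1\eps$, and $s_3s_1$ is the class of the quaternion $i+j$. The quaternion identity $(i+j)(j-k)=-2k\omega^{-1}$ says that $s_3s_1=k\omega^{-1}h$ in $\Pi$. The element $\omega$ commutes with $\alpha$ and fixes $\eps$, so $-s_3\eps=k\alpha^{-1}e_1$. This gives the second formula.

Eight translates of $\eps$ meet at $v$. Four of them, $q\eps$ for $q\in V_0$, point outward. The other four, $q\alpha^{-1}\eps$, point inward. Applying $\tau_4$ describes the translates of $\eps'$ at $\tau_4v$. The boundary of the $3$-cell around $\tau_4v$ is the sum of the dual $2$-cells with the corresponding signs. For one orientation of this $3$-cell, that is the third formula.
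\end{proof}

\begin{thm}\label{thm:alg}
The formulas (\ref{eq:diffs}) define an exact sequence of $\Z_2[\![\So]\!]$-modules
\begin{multline*}
0\to\Z_2[\![\So/G_{24}']\!]\to\Z_2[\![\So/C_6']\!]\to\Z_2[\![\So/C_6]\!]\\
\to\Z_2[\![\So/G_{24}]\!]\to\Z_2\to0 .
\end{multline*}
It is isomorphic to the algebraic duality resolution.
\end{thm}

\begin{proof}
The complex is the inverse limit of the finite cellular chain complexes $C_*(\HH/\Delta_U;\Z/2^m)$, over $m$ and the open normal subgroups $U$ of $H$ contained in $K$. Their homology groups are $H_*(\Delta_U;\Z/2^m)\cong H_*(U;\Z/2^m)$. The limit of these is $\Z_2$, concentrated in degree zero.

The resolution of \cite{Bea} is an exact sequence of the same length, with the same augmentation and with $\Z_2[\![\So/C_6]\!]$ in degrees $1$ and $2$. As $\Z_2[\![H]\!]$-modules, $\Z_2[\![\So/C_6]\!]$ and $\Z_2[\![\So/C_6']\!]$ are projective. They are indecomposable, being free of rank one over the completed group ring of the Sylow pro-$2$ subgroup. Both resolutions are therefore obtained from the kernel of the augmentation by taking two successive projective covers, and so they are isomorphic.
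\end{proof}

\begin{rmk}
The relation $\partial\partial e_2=0$ can be checked without geometry. It follows from the identity $\alpha k^{-1}\omega'\alpha=\frac12(-1-i+j+k)$, whose right side lies in $G_{24}$.
\end{rmk}

\subsection{The topological resolution}

Now let $R=E^{h\So}$ and $A=E^{h\{\pm1\}}$, and put $Y_n=A(X_n)$.

\begin{thm}\label{thm:top}
The tower of commutative $R$-algebras
\[
R\simeq Y_3\to Y_2\to Y_1\to Y_0\to Y_{-1}=0
\]
has the following properties.
\begin{enumerate}
\item It is self-dual: there are cofiber sequences, compatible as $n$ varies,
\[
D_RY_{2-n}\xrightarrow{\ \lambda\circ D\eta\ }R\xrightarrow{\ \eta\ }Y_n .
\]
\item The fibers of $Y_n\to Y_{n-1}$, for $n=0,1,2,3$, are
\[
E^{hG_{24}},\qquad\Sigma^{-1}E^{hC_6},\qquad\Sigma^{-2}E^{hC_6'},\qquad\Sigma^{45}E^{hG_{24}} .
\]
So the tower is a resolution of the form (\ref{eq:BG}).
\item The functor $\pi_*F_R(-,E)$ takes this resolution to the completed tensor product of $E_*$ with that of Theorem~\ref{thm:alg}.
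\item The spectra $E^{hC_6}$ and $E^{hC_6'}$ are summands of $A$, and the middle map between them is induced by the endomorphism $(1+\omega'+\omega'^2)(1+k\alpha^{-1})$ of $A$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:lefschetz} to (\ref{eq:retract}) with $\tau=\tau_4$. The element $\lambda\in G$ normalizes $\Delta$. It gives compatible equivalences of rings $Y_{2-n}\to A(\tau_4X_{2-n})$, covering the automorphism $\lambda$ of $R$. This proves (1).

The $n$th fiber is $F(X_n/X_{n-1},A)^{h\Delta}$. For $n=0,1,2$ we read it off from Proposition~\ref{prop:chains}, using the fact that an orientation-preserving action of $\Z/3$ on a sphere is stably trivial at the prime $2$. By (1) and Corollary~\ref{cor:shift}, the last fiber is $\Sigma F(E^{hG_{24}},L_{K(2)}S)$. Bobkova proved that $F(E^{hG_{24}},L_{K(2)}S)\simeq\Sigma^{44}E^{hG_{24}}$ \cite{Bob}, and (2) follows.

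We have $\pi_*F_R(A,E)=E_*[\![H]\!]$, on which $\Delta$ acts by translation on $H$. This is an induced module for each finite subgroup. By (\ref{eq:eval}), the complex in (3) is therefore $E_*[\![H]\!]\otimes_{\Z[\Delta]}C_*(\HH)$, as claimed.

Finally, the middle map is induced by $X_2/X_1\to\Sigma X_1/X_0$. Both sides are wedges of $2$-spheres with stabilizers of order $3$. At the prime $2$ they are stably retracts of $\Sigma^2\Delta_+$, so an equivariant map between them is determined by its effect on homology. This proves (4).
\end{proof}

\section{Edges and Atkin--Lehner involutions}

Fix a prime $\ell\equiv\pm3$ mod $8$. From here on we use (\ref{eq:setup}) with
\[
G''=\Z_2^\times,\qquad H=\nu^{-1}\langle2,\ell\rangle\subset\bar G .
\]
Then $H$ has index two and $R$ is the spectrum $\tilde S$ of \cite{Beh2}. Any element of $\bar G\setminus H$ acts on $R$ by $\sigma$. Because we have taken fixed points for the scalars, an isogeny with square $-\ell$ acts on $A$ as an involution.

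For any discrete group $\Delta$ with a homomorphism to $H$, write $Q(\Delta)=A^{h\Delta}$. We call $\Delta$ a \emph{half} if
\[
D_RQ(\Delta)\xrightarrow{\sigma\circ D\eta}R\xrightarrow{\eta}Q(\Delta)
\]
is a cofiber sequence of spectra. This section shows that the property is unaffected by attaching certain edges to $\Delta$.

An \emph{Atkin--Lehner involution} is an element of order two with $\nu=\ell$. The group $\Pi\cap H$ contains one: $\tau_2$ if $\ell\equiv3$, and $\tau_4s_2s_3$ if $\ell\equiv5$ mod $8$.

\begin{prop}\label{prop:AL}
All Atkin--Lehner involutions in $H$ are conjugate in $H$.
\end{prop}

\begin{proof}
Each is represented by a quaternion with square $-\ell$, so they are conjugate in $\bar G$ by the Skolem--Noether theorem. The norms from $\Q_2(\sqrt{-\ell})$ form a subgroup of index two in $\Q_2^\times$ which does not contain $2$. The centralizer of such an involution is therefore not contained in $H$.
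\end{proof}

Suppose $\Delta$ contains a copy of $V$ mapping identically to $H$. Let $F\subset H$ be a finite subgroup acting orthogonally on a real line $L$, with kernel $F_0\subset V$. If $F\ne F_0$, put $\Delta'=\Delta*_{F_0}F$. If $F=F_0$, choose $g\in H$ with $g^{-1}Fg\subset V$, and let $\Delta'$ be the resulting HNN extension, with stable letter mapping to $g$.

In both cases we say that $\Delta'$ is obtained by \emph{attaching an edge}. The space $B\Delta'$ is obtained from $B\Delta$ by attaching the disk bundle of $L$ over $BF$. So the fiber of $Q(\Delta')\to Q(\Delta)$ is
\[
J=(A\otimes S^{-L})^{hF}.
\]
Let $F^{ev}$ be the even subgroup of $F$, and $F_1$ a Sylow $2$-subgroup of $F^{ev}$. The edge is \emph{ordinary} if $F_1$ is trivial, or is generated by an Atkin--Lehner involution acting nontrivially on $L$.

We will use twisted transfers. The cube roots of unity $c\in E_0$ lift to $\pi_0A^{hF^{ev}}$, since $E$ is equivariantly an algebra over the spherical Witt vectors of $\F_4$. For an $A$-module $I$ with semilinear $F$-action, define
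\[
t_c\colon I^{hF_1}\to I^{hF},\qquad t_c(x)=\operatorname{tr}_{F_1}^F(cx).
\]
Restriction followed by $t_c$ is multiplication by $\operatorname{tr}(c)$. The index $[F^{ev}:F_1]$ is odd, so for some $c$ this element is nonzero in $\F_4$ and hence a unit. Thus $I^{hF}\to I^{hF_1}$ is split injective.

\begin{prop}\label{prop:selfdual}
For an ordinary edge, $D_RJ\simeq\Sigma^{-1}J$.
\end{prop}

\begin{proof}
The norm equivalence gives $D_RJ\simeq(D_RA\otimes S^L)^{hF}$. It therefore suffices to show that $I=D_RA\otimes S^{1+2L}$ is $F$-equivariantly equivalent to $A$.

Apply Proposition~\ref{prop:theta} to the model $\Pi\cap H$. It shows that $I$ is a free $A$-module on one generator $x$ of degree zero. We can choose $x$ to lift to $I^{hF_1}$. Indeed, if $F_1$ is nontrivial, then by Proposition~\ref{prop:AL} we may conjugate its generator to a half-turn of $\HH$, for which $S^{\HH}=S^{1+2L}$.

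The group $F$ acts semilinearly on the line $\pi_0I\otimes_{\pi_0A}\F_4$. The subgroup $F^{ev}$ is generated by $F_1$ and $F^{ev}\cap V$. The first acts trivially on this line because it is a $2$-group. The second acts trivially by Proposition~\ref{prop:theta}, since $V$ preserves the orientation of $\HH$.

So $t_c(x)$ reduces to $cx$ if $F=F^{ev}$, and otherwise to $cx+c^2g(x)$ with $g\in F\setminus F^{ev}$. This is nonzero for some $c$. For that $c$, the class $t_c(x)\in\pi_0I^{hF}$ defines an equivariant equivalence $A\to I$.
\end{proof}

\begin{prop}\label{prop:split}
Suppose $\Delta$ has dense image and contains an Atkin--Lehner involution. For an ordinary edge there is an equivalence of $R$-modules $Q(\Delta')\simeq Q(\Delta)\oplus J$ carrying $\eta$ to $(\eta,0)$.
\end{prop}

\begin{proof}
Choose $\gamma_1,\gamma_2,\gamma_3\in\Delta$ mapping to generators of an open uniform subgroup of $H$. Every element of that subgroup is a product of $2$-adic powers of these generators \cite{DDMS}. Form $\Delta^+$ by amalgamating $\Delta$ with a copy of the discrete group $\Z_2$ along each $\gamma_m^{\Z}$. Then $\Delta^+$ surjects onto $H$. Both $\Z$ and the discrete group $\Z_2$ are models of $\Z_2$, so Proposition~\ref{prop:descent} shows that $Q(\Delta^+)\to Q(\Delta)$ is an equivalence.

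Let $\Delta''$ be obtained by attaching the same edge with $F$ replaced by $F_1$. Then $\Delta''$ is $\Delta*\Z$ or $\Delta*F_1$. In either case $\Delta\to\Delta^+$ extends to a homomorphism $\Delta''\to\Delta^+$ over $H$. In the first case we lift the image of the new generator. In the second we use Proposition~\ref{prop:AL} and lift a conjugating element.

It follows that $Q(\Delta'')/R\to Q(\Delta)/R$ has a section, where $/R$ denotes the cofiber of the unit. Its boundary map is therefore null. That boundary map is the composite
\[
Q(\Delta)/R\to\Sigma J\to\Sigma(A\otimes S^{-L})^{hF_1},
\]
in which the second map is split injective. So the first map is null, and $J\to Q(\Delta')/R$ has a retraction. This retraction and the restriction to $Q(\Delta)$ give the equivalence.
\end{proof}

To remove the extra summand we adapt a cancellation argument of Evans \cite{Eva}.

\begin{prop}\label{prop:cancel}
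Let $Z$ be a spectrum with each $\pi_t(Z\otimes\Phi)$ finite, and let $f_m\colon Z_m\to R$ be maps for $m=1,2$. If the maps $(f_m,0)\colon Z_m\oplus Z\to R$ are equivalent over $R$, then so are $f_1$ and $f_2$.
\end{prop}

\begin{proof}
Write $Z$ as a filtered colimit of compact $K(2)$-local spectra $Z_\beta$. These lie in the thick subcategory generated by $\Phi$ \cite{HSt}, so all the groups $[\Sigma^tZ_\beta,Z]$ are finite. Hence $[Z,Z]=\lim[Z_\beta,Z]$. Composition is continuous for the limit topology, so $[Z,Z]$ is a profinite ring. Finite rings have stable range one, and by compactness so do profinite rings: if $d$ and $u$ generate the unit left ideal, then some $d+tu$ is invertible.

Let $\left[\begin{smallmatrix}p&q\\ r&d\end{smallmatrix}\right]\colon Z_1\oplus Z\to Z_2\oplus Z$ be an equivalence over $R$, so that $f_2p=f_1$ and $f_2q=0$. Its inverse provides a relation $r^*q+d^*d=1$. Choose $t$ with $d+tr^*q$ invertible. After composing with the automorphism $\left[\begin{smallmatrix}1&0\\ tr^*&1\end{smallmatrix}\right]$ over $R$, we may assume that $d$ is invertible. Then $p-qd^{-1}r$ is an equivalence $Z_1\to Z_2$ over $R$.
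\end{proof}

\begin{cor}\label{cor:half}
Under the hypotheses of Proposition~\ref{prop:split}, $\Delta'$ is a half if and only if $\Delta$ is.
\end{cor}

\begin{proof}
Passing from $\Delta$ to $\Delta'$ adds a summand $\Sigma^{-1}J$ to the fiber of $\eta$, and a summand $D_RJ$ to the dual. Both map trivially to $R$, and they are equivalent by Proposition~\ref{prop:selfdual}. The spectrum $J$ is $\Sigma^{-1}A^{hF}$ or the fiber of $A^{hF}\to A^{hF_0}$. So it is built from fixed points of closed subgroups of $G$, and Proposition~\ref{prop:cancel} applies.
\end{proof}

\section{The spectra $Q(\ell)$}

The tetrahedron supplies one half. If $\ell\equiv3$ mod $8$, let $\eps=F_1\cap F_3$ and $\tau=\tau_2$. If $\ell\equiv5$ mod $8$, let $\eps=F_2\cap F_3$ and $\tau=\tau_4$. Here $F_m$ again denotes a face of $T$. Let $B\subset V$ be the group of rotations about $\eps$. It is generated by $i+j$ in the first case and by $1+i$ in the second. Put
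\[
\Delta_0=V*_B\langle B,\tau\rangle .
\]

\begin{prop}\label{prop:base}
The group $\Delta_0$ is a half, has dense image in $H$, and contains an Atkin--Lehner involution.
\end{prop}

\begin{proof}
By (\ref{eq:nu}) we have $\Pi\cap H=W^+\rtimes\langle\tau\rangle$. This group acts on the connected graph $X_1$ of Section~\ref{sec:cells}, with one orbit of vertices and one of edges, and $\tau$ reverses $\eps$. So the Borel construction on $X_1$ is $B\Delta_0$, and $\Delta_0$ surjects onto $\Pi\cap H$. The subgroup $\langle B,\tau\rangle$ contains an Atkin--Lehner involution.

The half-turn $\tau_3$ exchanges $\eps$ with the opposite edge. It is not in $H$, so it gives an equivalence $A(X_1)\to A(\tau_3X_1)$ covering $\sigma$. Now apply Proposition~\ref{prop:lefschetz} to (\ref{eq:retract}) with $n=1$.
\end{proof}

Let $\Gamma_\ell=\OO[\frac1{2\ell}]^\times/\Z[\frac1{2\ell}]^\times$. Behrens and Lawson proved that it is dense in $H$ \cite{BL}. Behrens identified the $K(2)$-local ring spectrum $Q(\ell)$ with the homotopy fixed points of $\OO[\frac1\ell]^\times\rtimes\mathrm{Gal}(\F_4/\F_2)$ on $E$ \cite{Beh2}. (He works over $\bar\F_2$; taking fixed points for the square of Frobenius gives this form.) That group is a central extension of $\Gamma_\ell$ by $\pm\ell^{\Z}$, which is a model of $\Z_2^\times$. Hence
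\[
Q(\ell)\simeq Q(\Gamma_\ell).
\]

The group $\Gamma_\ell$ acts on the tree of $\mathrm{PGL}_2(\Q_\ell)$. Since $\OO$ has class number one, the action is transitive on vertices, and the standard vertex $o$ has stabilizer $V$. By Bass--Serre theory, $\Gamma_\ell$ is obtained from $V$ by attaching one edge for each orbit of edges of the tree.

\begin{prop}\label{prop:tree}
If $\ell\equiv3$ mod $8$, all of these edges are ordinary. If $\ell\equiv5$ mod $8$, all but one are ordinary, and attaching the remaining one to $V$ gives
\[
\Delta_1=V*_B\langle B,w\rangle,\qquad w=mj+nk,\quad m^2+n^2=\ell .
\]
\end{prop}

\begin{proof}
An even element reversing an edge has $\nu=\ell$. So an edge at $o$ is ordinary unless it is fixed pointwise by an even involution of $V$, that is, by $i$, $j$, or $k$. The edges at $o$ are the lines in $\F_\ell^2$, and those fixed by $i$ are its eigenlines. There are none when $\ell\equiv3$ mod $8$.

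When $\ell\equiv5$ mod $8$, the elements $i,j,k$ have six eigenlines in all. The group $V$ permutes them transitively, so each eigenline of $i$ has stabilizer $B$. The involution $w$ normalizes $B$ and has norm $\ell$. It therefore reverses the edge from $o$ to $wo$, and $B$ fixes that edge.
\end{proof}

\begin{thm}\label{thm:Q}
For every prime $\ell\equiv\pm3$ mod $8$, there is a cofiber sequence of spectra
\[
D_{\tilde S}Q(\ell)\xrightarrow{\ \sigma\circ D\eta\ }\tilde S\xrightarrow{\ \eta\ }Q(\ell).
\]
\end{thm}

\begin{proof}
We must show that $\Gamma_\ell$ is a half.

Suppose $\ell\equiv3$ mod $8$. Then $\ell$ is a sum of three squares, so $\Gamma_\ell$ contains an Atkin--Lehner involution. The edge defining $\Delta_0$ is ordinary, since the even subgroup of $\langle B,\tau_2\rangle$ is $\langle\tau_2\rangle$. So $\Gamma_\ell*_V\Delta_0$ is obtained by attaching ordinary edges to either $\Delta_0$ or $\Gamma_\ell$. Proposition~\ref{prop:base} and Corollary~\ref{cor:half} finish this case.

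Suppose $\ell\equiv5$ mod $8$. The torus $\Q_2(i)^\times/\Q_2^\times$ is isomorphic to $B\times\Z_2$, and $\nu$ maps it onto $\langle2,5\rangle$. Any element of it with $\nu\notin\langle2\rangle$ is therefore a topological generator modulo $B$. Both $jw$ and $j\lambda$ are such elements.

Let $\Omega\subset H$ be the closed subgroup generated by the torus and $j$. For $x=w$ or $x=\lambda$, the map
\[
\langle B,j\rangle*_B\langle B,x\rangle\to\Omega
\]
is a model, since on subgroups of index two it is the inclusion $B\times\Z\to B\times\Z_2$. The underlying discrete group $\Omega^\delta$ is also a model of $\Omega$. By Proposition~\ref{prop:descent}, there are equivalences of $R$-algebras
\[
Q(\Delta_0)\xleftarrow{\ \sim\ }Q(V*_{\langle B,j\rangle}\Omega^\delta)\xrightarrow{\ \sim\ }Q(\Delta_1),
\]
and the images of $\Delta_0$ and $\Delta_1$ have the same closure. So $\Delta_1$ is a half with dense image, and it contains the Atkin--Lehner involution $w$. By Proposition~\ref{prop:tree} and Corollary~\ref{cor:half}, $\Gamma_\ell$ is a half.
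\end{proof}

\end{document}
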